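\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\operatorname{\mathbb{E}}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\vc}[1]{\bm{#1}}
\newcommand{\K}{\mathsf{K}}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\abs}[1]{\left\vert #1 \right\vert}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\newcommand{\idiff}[1]{\,\mathrm{d}#1}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cost}{\mathrm{cost}}
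\newcommand{\opt}{\mathrm{opt}}

\title[Chasing Convex Bodies in Euclidean Space]{The Competitive Ratio of Convex Body Chasing \\ in Euclidean Space Is Linear}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In convex body chasing, a player visits convex sets that are revealed one at a time
and competes with an opponent who sees them all in advance.
In Euclidean space of dimension $n$, the optimal competitive ratio has been known to
lie between $\sqrt{n}$ and $n$.  This paper proves that it has order $n$, and that the same
holds in every $n$-dimensional normed space.
We also determine the Euclidean ratio for $N$ requests up to a factor of order $\sqrt{\log n}$.
The upper bound for $N$ requests comes from the log-concave density associated with the Wills functional.
The lower bound comes from a cascade of random hyperplanes.
\end{abstract}

\maketitle

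\section{Introduction and Main Results}

Convex body chasing is the basic geometric model for making decisions
when the future is unknown and change is costly.  Friedman \& Linial~\cite{FL93}
introduced the problem in 1993, and they asked how the price of not knowing the future
depends on the dimension.  In this paper, we find the order of this price in Euclidean space
and, as a consequence, in every normed space.  Our upper bound for short request sequences uses a probabilistic method
that was developed to study the intrinsic volumes of a convex body~\cite{LMNPT20}.

\subsection{Convex Body Chasing}

The symbol $n$ always refers to the dimension.  We write $\norm{\cdot}$ for the
Euclidean norm on $\R^n$, except in this subsection, where it may be any norm.
The standard basis vectors are $\mathbf{e}_1, \mathbf{e}_2, \dots$, and logarithms are natural.

\begin{definition}[Chasing]
A \emph{request} is a nonempty, closed, convex subset of a normed space $X$.
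An \emph{online algorithm} starts at $\vc{x}_0 = \vc{0}$ and receives requests
$\K_1, \dots, \K_N$.  It must choose a point $\vc{x}_t \in \K_t$ before it sees $\K_{t+1}$,
and it may use randomness.  Its cost and the \emph{offline optimum} are
$$
\cost := \sum_{t=1}^N \norm{\vc{x}_t - \vc{x}_{t-1}}
\quad\text{and}\quad
\opt := \min \Big\{ \sum_{t=1}^N \norm{\vc{y}_t - \vc{y}_{t-1}} :
	\vc{y}_0 = \vc{0},\ \vc{y}_t \in \K_t \Big\}.
$$
\end{definition}

\begin{definition}[Competitive Ratio]
An algorithm is \emph{$\rho$-competitive} if there is a number $\beta$ such that
$\E \cost \leq \rho \cdot \opt + \beta$ for every fixed sequence of requests.
Let $\rho(X)$ be the infimum of the values $\rho$ that some algorithm achieves in $X$.
For the Euclidean space $\R^n$, we abbreviate this quantity to $\rho_n$.
We write $\rho_n(N)$ when only sequences of at most $N$ requests are allowed.
\end{definition}

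The classical lower bound comes from a cube.

\begin{example}[The Cube] \label{ex:cube}
Draw independent random signs $\eta_1, \dots, \eta_n$, and request the hyperplanes
$\K_t = \{ \vc{z} \in \R^n : z_t = \eta_t \}$.  An online algorithm pays at least one unit
per request, on average.  The offline player walks straight to the vertex
$(\eta_1, \dots, \eta_n)$.  Therefore, $\rho_n \geq \sqrt{n}$; see~\cite{FL93}.
In the $\ell_\infty$ norm, the same requests force the ratio $n$.
\end{example}

The best general upper bounds are due to Sellke~\cite{Sel20}.  Argue et al.~\cite{AGGT21}
independently obtained bounds of the same order in Euclidean space.

\begin{fact}[Upper Bounds from the Steiner Point] \label{fact:sellke}
Every $n$-dimensional normed space admits a deterministic $n$-competitive algorithm.
In Euclidean space, $\rho_n(N) \leq \mathrm{const} \cdot \sqrt{n \log N}$ for $N \geq 2$.
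\end{fact}

The second statement shows that Example~\ref{ex:cube} is nearly the worst case
among short sequences.  It leaves open whether $\rho_n$ has order $\sqrt{n}$, order $n$,
or something in between.  To our knowledge, the order of the Euclidean lower bound
has not been improved since~\cite{FL93}.

\subsection{The Competitive Ratio Is Linear}

Our main theorem settles this question.

\begin{theorem}[Chasing in Euclidean Space] \label{thm:linear}
For every dimension $n$,
$$
\frac{n}{20000} \leq \rho_n \leq n.
$$
The lower bound holds even when every request is a hyperplane.
\end{theorem}

We have not tried to optimize the constant.
The Euclidean case turns out to control all the others.

\begin{corollary}[Chasing in Normed Spaces] \label{cor:norms}
There is a universal constant $c > 0$ such that every $n$-dimensional
normed space $X$ satisfies $c n \leq \rho(X) \leq n$.
\end{corollary}

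In other words, the algorithm behind Fact~\ref{fact:sellke} is optimal,
up to a universal constant, no matter how distance is measured.
The proofs appear in Sections~\ref{sec:pf-linear} and~\ref{sec:norms}.

\subsection{The Number of Requests}

We can also describe how the ratio climbs from $\sqrt{n}$ to $n$ as the sequences get longer.

\begin{theorem}[Chasing $N$ Requests] \label{thm:horizon}
For all $N \geq n \geq 2$,
$$
\frac{1}{40000} \min\left\{ n,\ \sqrt{\frac{n \log N}{\log n}} \right\}
	\leq \rho_n(N) \leq
	\min\left\{ n,\ 300 \sqrt{n \log(\e + N/n)} \right\}.
$$
\end{theorem}

The upper bound replaces the factor $\log N$ in Fact~\ref{fact:sellke} with $\log(\e + N/n)$.
As a result, the theorem is sharp at both ends: $\rho_n(N)$ has order $\sqrt{n}$ when
$N$ is proportional to $n$, and it has order $n$ when $N \geq n^n$.
In between, the two bounds differ by a factor of order at most $\sqrt{\log n}$,
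which we have not been able to remove.

\subsection{The Wills Density}

The sum of the intrinsic volumes of a convex body $\K \subset \R^n$ is called the Wills functional.
Hadwiger~\cite{Had75} expressed it as a distance integral:
\begin{equation} \label{eqn:wills}
W(\K) := \sum_{j=0}^n V_j(\K) = \int_{\R^n} \e^{-\pi \dist^2(\vc{x}, \K)} \idiff{\vc{x}}.
\end{equation}
Lotz et al.~\cite{LMNPT20} normalized the integrand to obtain a log-concave probability density.
They then used moment inequalities for this density to show that the intrinsic volumes concentrate.

We apply their method to a family of sets that changes with time.
The density suits this purpose because its barycenter belongs to $\K$.
Indeed, the gradient of the exponent has mean zero, so a random point
and its projection onto $\K$ have the same mean.
In Section~\ref{sec:wills}, we extend the construction from a single body to a history of requests.
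The logarithm of the total mass serves as a potential, and an exponential moment
of the information content keeps the barycenter close to the latest request.
In Section~\ref{sec:upper}, a variance inequality converts lost mass into a bound
on the distance traveled.

This analysis also specifies what a hard sequence must do (Remark~\ref{rem:hard}).
Sections~\ref{sec:online} and~\ref{sec:offline} construct such a sequence.
The verification there is elementary, and it can be read without the earlier sections.

\subsection{Related Work}

This section places the results in context and identifies the ideas that we have borrowed.

\subsubsection{Algorithms}

Friedman \& Linial~\cite{FL93} gave a competitive algorithm in the plane.
Bubeck et al.~\cite{BLLS19} proved that $\rho_n$ is finite in every dimension,
with an exponential bound.  The papers~\cite{Sel20,AGGT21} combine the work function
with the Steiner point, and their potential is a version of the first intrinsic volume.
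We use the work function and the doubling of scales in the same way as~\cite{AGGT21}.

\subsubsection{Nested Requests}

When the requests decrease under inclusion, Bubeck et al.~\cite{BKLLS20} achieve the ratio
$O(\sqrt{n \log n})$ by following the Gaussian-weighted centroid of a parallel body.
Their algorithm is the closest relative of ours.
Theorem~\ref{thm:linear} shows that the general problem is polynomially harder than the nested one.
Intrinsic volumes also serve as potentials in contextual search~\cite{PS18},
and extensions of the Wills functional to log-concave functions appear in~\cite{AHY21}.

\subsubsection{Recursive Lower Bounds}

Bubeck, Coester \& Rabani~\cite{BCR23} disproved the randomized $k$-server conjecture
with a recursive construction in which the offline player profits from the fluctuations
of a random walk at every scale.  We use the same source of profit.
Their metric spaces are built to order, whereas we must work with convex sets
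and spend only one dimension on each scale.  The principle that displacements
at different scales can add in squares is familiar from Jones's
traveling salesman theorem~\cite{Jon90}.

\section{Work Functions and Distance Integrals}
\label{sec:wills}

We begin by attaching a log-concave density to each initial segment of a request sequence.
This section estimates the mass of the density and locates its barycenter.

\subsection{The Work Function}

Fix requests $\K_1, \dots, \K_N$ in Euclidean space, and let $\opt_t$ be the offline
optimum for the first $t$ of them.

\begin{definition}[Work Function]
For $t \geq 1$ and $\vc{x} \in \R^n$, set
$$
w_t(\vc{x}) := \min \Big\{ \norm{\vc{x} - \vc{y}_t} + \sum_{u=1}^t \norm{\vc{y}_u - \vc{y}_{u-1}} :
	\vc{y}_0 = \vc{0},\ \vc{y}_u \in \K_u \Big\}.
$$
\end{definition}

The following properties are standard.

\begin{proposition}[Properties of the Work Function] \label{prop:work}
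The function $w_t$ is convex and $1$-Lipschitz, and its minimum value is $\opt_t$.
For each $\vc{x} \in \R^n$,
$$
\norm{\vc{x}} \leq w_t(\vc{x}) \leq w_{t+1}(\vc{x})
\quad\text{and}\quad
w_t(\vc{x}) = w_t(\vc{y}) + \norm{\vc{x} - \vc{y}} \quad\text{for some $\vc{y} \in \K_t$.}
$$
\end{proposition}

\begin{proof}
Partial minimization of a jointly convex function preserves convexity.
The Lipschitz bound and the two inequalities follow from the triangle inequality.
If $\vc{y}$ is the last point of a path that attains $w_t(\vc{x})$, then
$w_t(\vc{x}) \geq w_t(\vc{y}) + \norm{\vc{x} - \vc{y}}$.  The Lipschitz bound gives the reverse inequality.
\end{proof}

\subsection{A Density for the Work Function}

For the rest of this section, we consider only times $t$ at which $\opt_t \leq 1$.
Other scales reduce to this one by dilation.

\begin{definition}[Wills Density of a Work Function] \label{def:density}
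Introduce the function
\begin{equation} \label{eqn:H}
H_t(\vc{x}) := n \cdot \min_{\vc{y} \in \R^n} \Big\{ w_t(\vc{y}) + \frac{\norm{\vc{x} - \vc{y}}^2}{48} \Big\}
	+ \frac{n \norm{\vc{x}}^2}{48}.
\end{equation}
Let $\vc{p}_t(\vc{x})$ be the unique minimizer in~\eqref{eqn:H}.
Define the \emph{mass}, the \emph{density}, and the \emph{center}:
$$
W_t := \int_{\R^n} \e^{-H_t(\vc{x})} \idiff{\vc{x}},
\qquad
\mu_t := \frac{\e^{-H_t}}{W_t},
\qquad
\vc{b}_t := 2 \int_{\R^n} \vc{x} \, \mu_t(\vc{x}) \idiff{\vc{x}}.
$$
\end{definition}

If we replace $w_t$ with the convex indicator of a body $\K$, the first term in~\eqref{eqn:H}
becomes a multiple of $\dist^2(\vc{x}, \K)$.  Thus, $W_t$ is a version of
the integral~\eqref{eqn:wills} with a Gaussian weight.
The minimum in~\eqref{eqn:H} is a Moreau envelope, so it is convex and continuously
differentiable, with gradient $(\vc{x} - \vc{p}_t(\vc{x}))/24$; see~\cite[Thm.~2.26]{RW98}.

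The first estimate says that the mass has only a limited distance to fall.

\begin{proposition}[Mass] \label{prop:mass}
The mass $W_t$ is nonincreasing in $t$, and
$$
\e^{-2n} \leq (48\pi/n)^{-n/2} \cdot W_t \leq 1.
$$
\end{proposition}

\begin{proof}
Monotonicity follows from Proposition~\ref{prop:work}.
The upper bound holds because $H_t(\vc{x}) \geq n \norm{\vc{x}}^2/48$.
Let $\vc{y}_\star$ minimize $w_t$, so that $\norm{\vc{y}_\star} \leq w_t(\vc{y}_\star) \leq 1$.
Choose $\vc{y} = \vc{y}_\star$ in~\eqref{eqn:H}, and complete the square:
$$
H_t(\vc{x}) \leq n \Big( 1 + \frac{1}{96} + \frac{\norm{\vc{x} - \vc{y}_\star/2}^2}{24} \Big).
$$
Integration yields $(48\pi/n)^{-n/2} \cdot W_t \geq 2^{-n/2} \e^{-97n/96} \geq \e^{-2n}$.
\end{proof}

\subsection{Information Content and the Center}

When $\vc{x} \sim \mu_t$, the random variable $H_t(\vc{x})$ differs from the information content
$-\log \mu_t(\vc{x})$ by a constant.  As in~\cite{LMNPT20}, we control it through
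an exponential moment.  Sharp bounds appear in~\cite{FMW16}, but a simple one is enough here.

\begin{proposition}[Information Content] \label{prop:info}
If $\vc{x} \sim \mu_t$, then $\E \e^{H_t(\vc{x})/2} \leq \e^{2n}$.
\end{proposition}

\begin{proof}
The minimizer $\vc{y}_\star$ of $w_t$ satisfies $H_t(\vc{y}_\star) \leq 2n$.
By convexity, $H_t((\vc{x} + \vc{y}_\star)/2) \leq H_t(\vc{x})/2 + n$.  Therefore,
$$
\int_{\R^n} \e^{-H_t(\vc{x})/2} \idiff{\vc{x}}
	\leq \e^{n} \int_{\R^n} \e^{-H_t((\vc{x} + \vc{y}_\star)/2)} \idiff{\vc{x}}
	= (2\e)^n \, W_t.
$$
Divide by $W_t$.
\end{proof}

This moment bound places the center extremely close to the latest request.

\begin{proposition}[Location of the Center] \label{prop:center}
We have $\norm{\vc{b}_t} \leq 4$ and $\dist(\vc{b}_t, \K_t) \leq 2 \e^{-n}$.
\end{proposition}

\begin{proof}
Draw $\vc{x} \sim \mu_t$, and abbreviate $\vc{p} := \vc{p}_t(\vc{x})$ and $H := H_t(\vc{x})$.
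The gradient $\nabla H_t(\vc{x}) = (n/24)(2\vc{x} - \vc{p})$ has mean zero, by integration by parts.
It follows that $\vc{b}_t = \E \vc{p}$.
Since $\norm{\vc{p}} \leq w_t(\vc{p}) \leq H/n$, Jensen's inequality and
Proposition~\ref{prop:info} give $\norm{\vc{b}_t} \leq \E H / n \leq 4$.

Suppose that $\vc{p} \notin \K_t$.  Proposition~\ref{prop:work} supplies a point $\vc{y} \in \K_t$
with $w_t(\vc{p}) = w_t(\vc{y}) + \norm{\vc{p} - \vc{y}}$.
As we move from $\vc{p}$ toward $\vc{y}$, the convex function $w_t$ decreases at unit rate.
The quadratic term inside the minimum in~\eqref{eqn:H} initially increases at rate at most
$\norm{\vc{x} - \vc{p}}/24$.  Because $\vc{p}$ is the minimizer, we must have
$\norm{\vc{x} - \vc{p}} \geq 24$, and so $H \geq 12 n$.  In this event,
$$
\dist(\vc{p}, \K_t) \leq w_t(\vc{p}) \leq H \leq 2 \e^{H/4} \leq 2 \e^{-3n} \e^{H/2}.
$$
The inequality between the two ends is trivial when $\vc{p} \in \K_t$.
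The distance to $\K_t$ is convex, so Proposition~\ref{prop:info} yields
$\dist(\vc{b}_t, \K_t) \leq \E \dist(\vc{p}, \K_t) \leq 2\e^{-n}$.
\end{proof}

\section{Movement of the Center}
\label{sec:upper}

Next, we show that the center can move only when the density loses mass.
The upper bound in Theorem~\ref{thm:horizon} follows when we add up the losses.

\subsection{A Variance Inequality}

We need one result of Brascamp \& Lieb~\cite[Thm.~4.1]{BL76}.

\begin{fact}[Covariance of a Strongly Log-Concave Density] \label{fact:BL}
Let $\mu$ be a probability density on $\R^n$ proportional to $\e^{-H}$, where
$H(\vc{x}) - \norm{\vc{x}}^2/(2s^2)$ is convex.  Then $\ip{\vc{h}}{\vc{x}}$ has variance
at most $s^2 \norm{\vc{h}}^2$ when $\vc{x} \sim \mu$.
\end{fact}

Write $\bar{\mu}$ for the barycenter of $\mu$.  Fact~\ref{fact:BL} applies equally
to every exponential tilt of $\mu$, so it bounds the second derivative of the
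cumulant generating function.  Hence,
$\log \E_{\mu} \e^{\ip{\vc{h}}{\vc{x} - \bar{\mu}}} \leq s^2 \norm{\vc{h}}^2/2$.
If $\nu$ is a probability density with $q \nu \leq \mu$ for some $q \in (0,1]$,
Jensen's inequality gives
$\ip{\vc{h}}{\bar{\nu} - \bar{\mu}} \leq \log(1/q) + s^2 \norm{\vc{h}}^2/2$.
Optimize over $\vc{h}$ to reach
\begin{equation} \label{eqn:shift}
q \nu \leq \mu \quad\text{implies}\quad
\norm{\bar{\nu} - \bar{\mu}} \leq s \sqrt{2 \log(1/q)}.
\end{equation}

\subsection{Lost Mass and Distance Traveled}

The densities $\mu_t$ satisfy the hypothesis of Fact~\ref{fact:BL} with $s^2 = 24/n$.

\begin{proposition}[One Step] \label{prop:step}
Assume that $t \geq 2$ and $\opt_t \leq 1$.  Define $\Delta_t := \log(W_{t-1}/W_t)$.  Then
$$
\norm{\vc{b}_t - \vc{b}_{t-1}} \leq \frac{30}{\sqrt{n}} \cdot \Delta_t \sqrt{\log(\e + 2/\Delta_t)}.
$$
The right-hand side is interpreted as zero when $\Delta_t = 0$.
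\end{proposition}

\begin{proof}
Abbreviate $\Delta := \Delta_t$.  Since $H_t \geq H_{t-1}$, we have $\e^{-\Delta} \mu_t \leq \mu_{t-1}$.
If $\Delta = 0$, the two densities agree.  If $\Delta \geq 1$, then~\eqref{eqn:shift} gives
$\norm{\bar{\mu}_t - \bar{\mu}_{t-1}} \leq s \sqrt{2\Delta} \leq \sqrt{2} \, s \Delta$.

If $0 < \Delta < 1$, we consider the part of the density that was removed.  Write
$\mu_{t-1} = \e^{-\Delta} \mu_t + (1 - \e^{-\Delta}) \nu$ for a probability density $\nu$.
Apply~\eqref{eqn:shift} to $\nu$ with $q = \Delta/2 \leq 1 - \e^{-\Delta}$:
$$
\norm{\bar{\mu}_t - \bar{\mu}_{t-1}} = (\e^{\Delta} - 1) \norm{\bar{\nu} - \bar{\mu}_{t-1}}
	\leq 2 s \Delta \sqrt{2 \log(2/\Delta)}.
$$
In all cases, the barycenter moves by at most $3 s \Delta \sqrt{\log(\e + 2/\Delta)}$.
Finally, $\vc{b}_t = 2 \bar{\mu}_t$ and $6s \leq 30/\sqrt{n}$.
\end{proof}

\subsection{Proof of the Upper Bound in Theorem~\ref{thm:horizon}}

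Fact~\ref{fact:sellke} gives $\rho_n(N) \leq n$.  This settles the case $N > \e^n$, where
$\log(\e + N/n) \geq n/2$.  Assume that $N \leq \e^n$.

The algorithm stays at the origin while $\opt_t = 0$.
Afterward, let $R_t$ be the integer power of two with $\opt_t \leq R_t < 2 \opt_t$.
Compute the center $\vc{b}_t$ for the dilated requests $\K_1/R_t, \dots, \K_t/R_t$,
and move to the point of $\K_t$ nearest to $R_t \vc{b}_t$.

An \emph{epoch} is a maximal interval of times on which $R_t$ takes a single value $R$.
By Proposition~\ref{prop:mass}, the losses $\Delta_t$ between consecutive times in an epoch
have a total $D \leq 2n$.  If $D > 0$, apply Jensen's inequality with the weights $\Delta_t / D$
to the concave function $u \mapsto \sqrt{\log(\e + u)}$:
\begin{equation} \label{eqn:sum}
\sum\nolimits_t \Delta_t \sqrt{\log(\e + 2/\Delta_t)}
	\leq D \sqrt{\log(\e + 2N/D)}
	\leq 2n \sqrt{\log(\e + N/n)}.
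\end{equation}
The last step holds because the middle expression increases with $D$.
By Proposition~\ref{prop:step}, the points $R \vc{b}_t$ travel at most
$60 R \sqrt{n \log(\e + N/n)}$ during the epoch.

We can only overestimate the cost by returning to the origin between epochs.
According to Proposition~\ref{prop:center}, the two trips add at most $8R$ to each epoch,
and the projections onto the requests add at most $2N \cdot 2\e^{-n} R \leq 4R$.
The values of $R$ are distinct powers of two, so their sum is less than $4 \opt$.  Altogether,
$$
\cost \leq 4 \big( 12 + 60 \sqrt{n \log(\e + N/n)} \big) \cdot \opt
	\leq 300 \sqrt{n \log(\e + N/n)} \cdot \opt. \eqno\qed
$$

\begin{remark}[What a Hard Sequence Must Do] \label{rem:hard}
Within an epoch, the steps with $\Delta_t \geq \delta$ move the center by
$O(\sqrt{n \log(\e + 1/\delta)})$ in total.  To force a ratio of order $n$, the requests must
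therefore remove mass in exponentially small pieces.  In other words, each request
should be costly for only an exponentially small share of the offline strategies.
A product $\prod_j (1 + s_j)$ with random signs in the $s_j$ behaves this way,
since its mean is carried by rare events.  Such products are not convex functions of the $s_j$.
But they can be written as
$$
\prod\nolimits_{j} (1 + s_j) = 1 + \sum\nolimits_j s_j \prod\nolimits_{i > j} (1 + s_i),
$$
which is an affine function of the rescaled variables $s_j \prod_{i>j} (1 + s_i)$.
We will request affine constraints and leave the rescaling to the offline player.
\end{remark}

\section{A Cascade of Random Hyperplanes}
\label{sec:online}

We turn to the lower bounds.  Both of them are special cases of the following result.

\begin{theorem}[Hard Sequences] \label{thm:hard}
Fix integers $m \geq 1$ and $G \geq 0$, and suppose that $n \geq (44G + 1) m$.
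There is a random sequence of $N_0 \leq n^{88G + 1}$ hyperplanes in $\R^n$,
where $N_0$ is not random, such that every online algorithm satisfies
$$
\E \cost \geq \frac{N_0}{\sqrt{2}},
\quad\text{while}\quad
\E \opt \leq \frac{301 \, N_0}{(G+1) \sqrt{m}}.
$$
\end{theorem}

This section describes the sequence and bounds the online cost.
The offline optimum is treated in Section~\ref{sec:offline}.
We may assume that $n = (44G+1)m$.  Indeed, extra coordinates can be left unconstrained,
and deleting them does not lengthen a path.

\subsection{The Construction}

The cascade has $L := 44G$ levels, grouped into $G$ generations of $44$ levels each.
For $j = 1, \dots, L$, define
$$
g_j := \lceil j/44 \rceil, \qquad
k_j := 3 m g_j^2, \qquad
T_j := k_j T_{j-1}, \qquad
D_j := m \sqrt{L} \, T_{j-1},
$$
where $T_0 := 1$.  The basis vectors of $\R^m$ are indexed modulo $m$,
so $\mathbf{e}_{i + m} = \mathbf{e}_i$.

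\begin{definition}[Random Words] \label{def:word}
A \emph{word of level $j$} is a random sequence of $T_j$ vectors in $\R^{jm}$.
The word of level zero consists of the single vector in $\R^0$.
To form a word of level $j \geq 1$, draw $k_j$ words of level $j-1$
and $k_j$ uniform random signs $\varepsilon_1, \dots, \varepsilon_{k_j}$, all independent.
Append the $m$ coordinates of $\varepsilon_i \mathbf{e}_i / D_j$
to every vector in the $i$th word, and concatenate the results.
We call the appended coordinates the \emph{$j$th block}.
\end{definition}

Draw a word $(\vc{a}_1, \dots, \vc{a}_T)$ of level $L$, where $T := T_L$.
Independently, draw uniform random signs $\eta_{t,c}$.
The requests arrive in $T$ rounds.  In round $t$, we present the $m$ hyperplanes
\begin{equation} \label{eqn:requests}
\K_{t,c} := \big\{ (\vc{x}, \vc{z}) \in \R^{Lm} \times \R^m :
	z_c = \eta_{t,c} \, ( 1 + \ip{\vc{a}_t}{\vc{x}} ) \big\}
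\quad\text{for $c = 1, \dots, m$.}
\end{equation}
Each round is a copy of Example~\ref{ex:cube} in the variable $\vc{z}$,
where the size of the cube is an affine function of $\vc{x}$.
The number of requests is $N_0 := mT$.  Since $m \leq n$ and $k_j \leq 3mG^2 \leq n^2$,
we have $N_0 \leq n^{88G+1}$.

\subsection{The Online Cost}

An online algorithm may try to shrink the cubes by moving $\vc{x}$.
We have chosen the numbers $D_j$ so that the savings it can foresee
never exceed the cost of the move.

\begin{proposition}[Online Cost] \label{prop:online}
On the requests~\eqref{eqn:requests}, every online algorithm satisfies
$\E \cost \geq N_0 / \sqrt{2}$.
\end{proposition}

\begin{proof}
We may assume that $\E \cost$ is finite.
Number the requests $u = 1, \dots, N_0$ in order of arrival.
Within this proof, $\vc{a}_u$, $\eta_u$, and $c_u$ denote the vector, the sign,
and the coordinate that appear in the $u$th request.
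Let $\mathcal{F}_u$ be generated by the randomness of the algorithm and the pairs
$(\vc{a}_v, \eta_v)$ with $v \leq u$.  The response $(\vc{x}_u, \vc{z}_u)$
is $\mathcal{F}_u$-measurable.

The sign $\eta_u$ is independent of $\vc{z}_{u-1}$, so the constraint~\eqref{eqn:requests} gives
\begin{equation} \label{eqn:online-z}
\E \ip{\eta_u \mathbf{e}_{c_u}}{\vc{z}_u - \vc{z}_{u-1}} = 1 + \E \ip{\vc{a}_u}{\vc{x}_u}.
\end{equation}
Introduce the forecast $\vc{\theta}_u := \E[ \sum_{v \geq u} \vc{a}_v \mid \mathcal{F}_u ]$.
Since $\vc{x}_0 = \vc{0}$, summation by parts and conditioning yield
\begin{equation} \label{eqn:online-x}
\E \sum\nolimits_u \ip{\vc{a}_u}{\vc{x}_u}
	= \E \sum\nolimits_u \Big\langle \sum\nolimits_{v \geq u} \vc{a}_v,\ \vc{x}_u - \vc{x}_{u-1} \Big\rangle
	= \E \sum\nolimits_u \ip{\vc{\theta}_u}{\vc{x}_u - \vc{x}_{u-1}}.
\end{equation}

Consider the $j$th block of $\vc{\theta}_u$.  The $j$th block of $\vc{a}_v$ has norm $1/D_j$,
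and it is constant along each subword of level $j - 1$.  Such a subword accounts for $m T_{j-1}$ requests.
The signs attached to later subwords are independent of $\mathcal{F}_u$, and they have mean zero.
Thus, the $j$th block of $\vc{\theta}_u$ has norm at most $m T_{j-1}/D_j = 1/\sqrt{L}$.
There are $L$ blocks, so $\norm{\vc{\theta}_u} \leq 1$.

Sum~\eqref{eqn:online-z} over $u$, and subtract~\eqref{eqn:online-x}:
$$
N_0 = \E \sum\nolimits_u \big\langle (-\vc{\theta}_u, \eta_u \mathbf{e}_{c_u}),\
	(\vc{x}_u - \vc{x}_{u-1}, \vc{z}_u - \vc{z}_{u-1}) \big\rangle
	\leq \sqrt{2} \, \E \cost.
$$
The last step is the Cauchy--Schwarz inequality.
\end{proof}

\section{The Offline Optimum}
\label{sec:offline}

The offline player knows which way the signs at each level happen to lean.
By leaning the other way, this player shrinks the cubes by a small factor at every level,
and these factors multiply.  The movements required at different levels are orthogonal.
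We perform them simultaneously, so their lengths add in squares.

\subsection{Plans}

It is enough to specify the variable $\vc{x}$ once per round.

\begin{definition}[Plan]
A \emph{plan} for a word $(\vc{a}_1, \dots, \vc{a}_{T_j})$ of level $j$ is a sequence
$\vc{y}_0, \dots, \vc{y}_{T_j}$ in $\R^{jm}$ with $\vc{y}_0 = \vc{y}_{T_j} = \vc{0}$.
It may depend on the whole word.  Its \emph{length} and its \emph{residual} are
$$
\Lambda := \sum_{t=1}^{T_j} \norm{\vc{y}_t - \vc{y}_{t-1}}
\quad\text{and}\quad
S := \sum_{t=1}^{T_j} \abs{1 + \ip{\vc{a}_t}{\vc{y}_t}}.
$$
\end{definition}

Given a plan for the word of level $L$, we can serve all $m$ requests of round $t$
from the single point with $\vc{x} = \vc{y}_t$ and
$\vc{z} = (1 + \ip{\vc{a}_t}{\vc{y}_t}) (\eta_{t,1}, \dots, \eta_{t,m})$.
By the triangle inequality,
\begin{equation} \label{eqn:opt-plan}
\opt \leq \Lambda + 2 \sqrt{m} \, S.
\end{equation}

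We construct plans by induction on the level.  For the plan at level $j$, define
$$
\alpha_j := \frac{\E S}{T_j}
\quad\text{and}\quad
\beta_j := \frac{\E \Lambda^2}{T_j^2}.
$$
At level zero, there is only one plan, and $\alpha_0 = 1$ and $\beta_0 = 0$.

\subsection{Leaning Against the Signs}
\label{sec:lean}

Fix a level $j \geq 1$, and abbreviate $k := k_j$ and $g := g_j$ and $D := D_j$.
Let $\varepsilon_1, \dots, \varepsilon_k$ be the signs from Definition~\ref{def:word}.
Introduce the trapezoidal profile
$$
\chi_i := \min\{ 1,\ 3i/k,\ 3(k-i)/k \} \quad\text{for $i = 0, 1, \dots, k$.}
$$
For $c = 1, \dots, m$, let $Y_c$ be the sum of $\chi_i \varepsilon_i$ over the indices
$1 \leq i \leq k$ that are congruent to $c$ modulo $m$.
Choose $\vc{\sigma} \in \{\pm 1\}^m$ so that $\sigma_c Y_c = \abs{Y_c}$ for each $c$.  Define
$$
\vc{\xi}_i := -\tfrac{1}{2} \chi_i \vc{\sigma}
\quad\text{and}\quad
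r_i := 1 + \varepsilon_i \ip{\mathbf{e}_i}{\vc{\xi}_i}.
$$
The vector $D \vc{\xi}_i$ is the intended position of the $j$th block during the $i$th subword,
and $r_i$ is the factor by which that position scales the cubes.  Observe that
\begin{equation} \label{eqn:xi}
\vc{\xi}_0 = \vc{\xi}_k = \vc{0}, \qquad
\norm{\vc{\xi}_i - \vc{\xi}_{i-1}}_{\infty} \leq \frac{3}{2k}, \qquad
r_i \geq \frac{1}{2}.
\end{equation}
On average, the factors are slightly less than one.

\begin{proposition}[Savings at One Level] \label{prop:savings}
We always have $\sum_{i=1}^k r_i \leq k$.  Moreover,
$$
\E \sum_{i=1}^k r_i \leq \Big( 1 - \frac{1}{11 g} \Big) k.
$$
\end{proposition}

\begin{proof}
By construction, $\sum_i r_i = k - \frac{1}{2} \sum_c \abs{Y_c}$.
The profile equals one on at least $k/3 = m g^2$ consecutive indices, so $\E Y_c^2 \geq g^2$.
A weighted sum of independent signs satisfies $\E Y_c^4 \leq 3 (\E Y_c^2)^2$.
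H{\"o}lder's inequality then gives $\E \abs{Y_c} \geq (\E Y_c^2 / 3)^{1/2} \geq g/\sqrt{3}$.
Therefore, the expected savings are at least
$m g / (2\sqrt{3}) = k / (6 \sqrt{3} \, g) \geq k/(11 g)$.
\end{proof}

\subsection{The Recursion}

We can now assemble the plans for the subwords into a plan for the word.

\begin{proposition}[Adding a Level] \label{prop:recursion}
There are plans for which, at each level $j = 1, \dots, L$,
$$
\alpha_j \leq \Big( 1 - \frac{1}{11 g_j} \Big) \alpha_{j-1} + \frac{1}{2 g_j^2}
\quad\text{and}\quad
\beta_j \leq \Big( 1 - \frac{1}{11 g_j} \Big) \beta_{j-1} + \frac{mL}{2 g_j^4}.
$$
\end{proposition}

\begin{proof}
Keep the notation of Section~\ref{sec:lean}.
Let $(\vc{a}^i_t)$ be the $i$th subword of level $j-1$, and let $(\vc{y}^i_t)$ be its plan,
with length $\Lambda_i$ and residual $S_i$.
Each of these plans depends only on its own subword.
In particular, $\Lambda_i$ and $S_i$ are independent of $\varepsilon_1, \dots, \varepsilon_k$.

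Let $\tau^i_t \in [0,1]$ be the fraction of the length $\Lambda_i$ that the $i$th plan
has covered by its step $t$.  If $\Lambda_i = 0$, set $\tau^i_0 := 0$ and $\tau^i_t := 1$ for $t \geq 1$.
At step $t$ of the $i$th subword, the new plan occupies the point
\begin{equation} \label{eqn:plan}
\Big( r_i \, \vc{y}^i_t,\ \ D \big[ \vc{\xi}_{i-1} + \tau^i_t (\vc{\xi}_i - \vc{\xi}_{i-1}) \big] \Big)
	\in \R^{(j-1)m} \times \R^m.
\end{equation}
This piece runs from $(\vc{0}, D\vc{\xi}_{i-1})$ to $(\vc{0}, D\vc{\xi}_i)$.
The pieces join up, and~\eqref{eqn:xi} ensures that the result begins and ends at the origin.

First, we bound the residual.  The corresponding vector of the word is
$(\vc{a}^i_t, \varepsilon_i \mathbf{e}_i/D)$.  By the definition of $r_i$,
one plus its inner product with~\eqref{eqn:plan} equals
$$
r_i \big( 1 + \ip{\vc{a}^i_t}{\vc{y}^i_t} \big)
	- (1 - \tau^i_t) \, \varepsilon_i \ip{\mathbf{e}_i}{\vc{\xi}_i - \vc{\xi}_{i-1}}.
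$$
The second term has magnitude at most $3/(2k) \leq 1/(2g^2)$.  Consequently,
$$
S \leq \sum_{i=1}^k r_i S_i + \frac{T_j}{2g^2}.
$$
Take the expectation, using independence and Proposition~\ref{prop:savings},
and divide by $T_j = k T_{j-1}$.  This is the bound for $\alpha_j$.

Next, we bound the length.  Set $J_i := D \norm{\vc{\xi}_i - \vc{\xi}_{i-1}}$.
At each step of the $i$th piece, the two components of~\eqref{eqn:plan} cover the
same fraction of their total lengths $r_i \Lambda_i$ and $J_i$.
The components are orthogonal, so the piece has length exactly
$(r_i^2 \Lambda_i^2 + J_i^2)^{1/2}$.  The Cauchy--Schwarz inequality gives
$$
\Lambda^2 = \Big( \sum_{i=1}^k \sqrt{r_i^2 \Lambda_i^2 + J_i^2} \Big)^2
	\leq \Big( \sum_{i=1}^k r_i \Big) \sum_{i=1}^k \Big( r_i \Lambda_i^2 + \frac{J_i^2}{r_i} \Big)
	\leq k \sum_{i=1}^k r_i \Lambda_i^2 + \frac{9}{2} m D^2.
$$
In the last step, we used $\sum_i r_i \leq k$, along with the bounds $1/r_i \leq 2$ and
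$J_i^2 \leq 9 m D^2/(4k^2)$ from~\eqref{eqn:xi}.
Take the expectation as before, and divide by $T_j^2$.
The bound for $\beta_j$ follows because $D^2/T_j^2 = m^2 L/k^2 = L/(9 g^4)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hard}}

In view of Proposition~\ref{prop:online}, it remains to solve the recursion.
Over the $44$ levels of generation $g$, the contraction factors multiply to
$$
\Big( 1 - \frac{1}{11 g} \Big)^{44} \leq \e^{-4/g} \leq \Big( \frac{g}{g+1} \Big)^4.
$$
Apply Proposition~\ref{prop:recursion} to these levels, multiply by $(g+1)^4$, and use $g + 1 \leq 2g$:
$$
\begin{aligned}
(g+1)^4 \, \alpha_{44g} &\leq g^4 \, \alpha_{44(g-1)} + 88 (g+1)^2; \\
(g+1)^4 \, \beta_{44g} &\leq g^4 \, \beta_{44(g-1)} + 352 \, m L.
\end{aligned}
$$
Sum over $g = 1, \dots, G$.  Since $\alpha_0 = 1$ and $\beta_0 = 0$ and $L = 44G$, we obtain
$$
\alpha_L \leq \frac{1 + 88 G (G+1)^2}{(G+1)^4} \leq \frac{88}{G+1}
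\quad\text{and}\quad
\beta_L \leq \frac{352 \cdot 44 \, m G^2}{(G+1)^4} \leq \frac{125^2 \, m}{(G+1)^2}.
$$
Substitute these estimates into~\eqref{eqn:opt-plan}:
$$
\E \opt \leq \big( \sqrt{\beta_L} + 2 \sqrt{m} \, \alpha_L \big) \, T
	\leq \frac{301 \sqrt{m} \, T}{G+1} = \frac{301 \, N_0}{(G+1)\sqrt{m}}. \eqno\qed
$$

\subsection{Proofs of Theorems~\ref{thm:linear} and~\ref{thm:horizon}}
\label{sec:pf-linear}

Consider a $\rho$-competitive algorithm, and average its guarantee over the random
sequence in Theorem~\ref{thm:hard}.  Dilating the requests multiplies both bounds
in that theorem by the same factor, so the additive constant is irrelevant.
Since $301\sqrt{2} < 426$, we conclude that
\begin{equation} \label{eqn:master}
\rho_n(N) \geq \frac{(G+1)\sqrt{m}}{426}
\quad\text{whenever}\quad
n \geq (44G+1) m \quad\text{and}\quad N \geq n^{88G+1}.
\end{equation}

For Theorem~\ref{thm:linear}, choose $m = 1$ and $G = \lfloor (n-1)/44 \rfloor$.
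Then $G + 1 \geq n/44$, and so $\rho_n \geq n/18744$.
The upper bound is Fact~\ref{fact:sellke}.

For the lower bound in Theorem~\ref{thm:horizon}, set $\ell := \min\{ n, (\log N)/(\log n) \} \geq 1$.
Choose $G = \lfloor (\ell - 1)/88 \rfloor$ and $m = \lfloor n/(44G+1) \rfloor \geq 1$.
Both conditions in~\eqref{eqn:master} hold.  Furthermore,
$G + 1 \geq \ell/89$ and $m \geq n/(88(G+1))$.  Therefore,
$$
\rho_n(N) \geq \frac{1}{426} \sqrt{\frac{n (G+1)}{88}} \geq \frac{\sqrt{n \ell}}{40000}.
$$
The upper bound was established in Section~\ref{sec:upper}. \qed

\begin{remark}[Compact Requests]
The random sequence has finitely many realizations, so one ball contains all of the offline paths.
Intersecting the requests with this ball does not help the online player.
Thus, the lower bounds remain valid if the requests must be compact.
\end{remark}

\section{Chasing in Other Norms}
\label{sec:norms}

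Finally, we transfer the lower bound to an arbitrary normed space.
The point is that chasing cannot become harder when we pass to a subspace or a quotient.

\subsection{Quotients of Subspaces}

We rely on a theorem of Milman~\cite{Mil85}.

\begin{fact}[Quotient of a Subspace] \label{fact:qs}
There is a universal constant $C$ with the following property.
Every $n$-dimensional normed space $X$ contains subspaces $F \subset E$ such that
$E/F$ has dimension at least $n/2$ and lies within Banach--Mazur distance $C$
of a Euclidean space.
\end{fact}

\subsection{Proof of Corollary~\ref{cor:norms}}

Let $Q : E \to E/F$ be the quotient map from Fact~\ref{fact:qs},
and fix a $\rho$-competitive algorithm for $X$.
Given a request $\K_t \subset E/F$, pass the request $Q^{-1}(\K_t) \subset X$ to this algorithm.
When it responds with $\vc{x}_t$, move to $Q \vc{x}_t \in \K_t$.
The map $Q$ is a contraction, so the online cost does not increase.

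Every vector in $E/F$ has a preimage with the same norm.
By lifting the increments of an optimal offline path one at a time,
we obtain a path in $X$ that has the same length and serves the lifted requests.
It follows that $\rho(E/F) \leq \rho(X)$.

Changing the norm by a distortion of at most $C$ changes competitive ratios by at most the factor $C$.
Theorem~\ref{thm:linear}, applied in dimension $\dim(E/F) \geq n/2$, now gives
$$
\rho(X) \geq \rho(E/F) \geq \frac{n}{40000 \, C}.
$$
The upper bound is Fact~\ref{fact:sellke}. \qed

\end{document}
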